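# Weak turbulence for the cubic wave equation on Kerr–AdS black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves that arbitrarily small smooth solutions of the defocusing conformal cubic wave equation can become arbitrarily large in high Sobolev norms outside any Kerr–AdS black hole obeying the strict Hawking–Reall bound, with Dirichlet conditions at infinity. No resonance condition is placed on the mass or the rotation. The cascade is driven by the event horizon, through a nonlinear Fermi golden rule for the long-lived modes.

## 1. Introduction

The behavior of linear waves outside a Kerr–AdS black hole, with Dirichlet conditions at the conformal boundary, depends on the Hawking–Reall bound [HR]. When the bound is violated there can be exponentially growing modes [Do]. When it holds, waves are bounded [HW] and decay, but in general only logarithmically [HS1, HS2]. The slow decay is carried by waves trapped near the boundary, and it corresponds to quasinormal frequencies exponentially close to the real axis [G1, G3].

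Much of the interest in these modes comes from the conjecture of Holzegel and Smulevici [HS1] that they make the black hole nonlinearly unstable. The difficulty, stressed in [DHMS], is that the trapped frequencies are only asymptotically resonant. It is therefore unclear whether small, very regular waves can exchange energy at all.

Kehle and Moschidis [KM] recently proved inflation of the $H^s$ norms, $s\ge4$, for a quasilinear cubic model on Schwarzschild–AdS, and noted that their proof extends to slow rotation. Their argument needs a resonance among the trapped modes, and it applies to a Baire generic set of masses. They also explain why it fails for the simplest nonlinear model,

$$\Box_g\Phi+2\Phi=|\Phi|^2\Phi,\qquad r\Phi|_{r=\infty}=0. \tag{1.1}$$

This paper treats (1.1), for every mass and throughout the strict Hawking–Reall range.

Put $y=1/r$ and $\psi=r\Phi$. Let $t^\star$ be a time function which is regular at the horizon $r=r_+$, with level sets $X=[0,1/r_+]_y\times\mathbb S^2$. Write
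$$\|\psi[0]\|_s=\|\psi|_{t^\star=0}\|_{H^s(X)}+\|\partial_{t^\star}\psi|_{t^\star=0}\|_{H^{s-1}(X)}.$$

**Theorem 1** (Main Theorem). *There is an absolute constant $s_0$ with the following property. Fix a Kerr–AdS black hole with $\Lambda=-3$, mass $M>0$ and rotation $|a|<\min(1,r_+^2)$, and fix a sufficiently small $y_0>0$. For every $s>1$ and $\delta>0$ there are a global smooth solution of (1.1) and a time $T>0$ such that:*

1. *$\|\psi[0]\|_s<\delta$;*
2. *$\|\psi|_{t^\star=T}\|_{H^s(\{y<y_0\})}>\delta^{-1}\|\psi[0]\|_s$;*
3. *if $s\ge s_0$, then $\|\psi|_{t^\star=T}\|_{H^s(\{y<y_0\})}>\delta^{-1}$.*

In particular, the zero solution is Lyapunov unstable in every sufficiently high Sobolev norm.

The mechanism is as follows. The lowest trapped mode with azimuthal number $k\gg1$ has frequency $k+2-c_*k^{-1/2}+O(k^{-1})$. Concavity of this expression obstructs four-wave resonances among such modes. However, two modes $k,k'$ can merge into the mode $k+k'+1$ by emitting a wave with azimuthal number $-1$ and frequency close to $1$. That wave is not trapped and may have any real frequency, so no tuning is needed. It falls into the black hole, so the merger is irreversible. A chain of mergers carries almost all of the energy to frequencies larger by any prescribed factor.

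**Remark.** (1) Nonlinear radiation damping by the Fermi golden rule is due to Sigal [Si] and Soffer–Weinstein [SW]. In that theory it causes relaxation, whereas here it causes growth. The expansion in Section 4 resembles the refined profiles of [CM]. The use of an approximate solution of high order follows [Gr], the slow switching in Section 5 comes from adiabatic theory [Ne], and the form of the conclusion goes back to [CKSTT].

(2) Theorem 1 concerns a scalar model, and does not settle the conjecture for the Einstein equations. It gives arbitrarily large finite growth, not a single unbounded orbit. The constant $s_0$ is not computed.

## 2. Proof of Theorem 1

Three results are needed. Proposition 2.2 describes the trapped modes, Proposition 2.4 assembles them into an approximate solution, and Proposition 2.6 bounds the linearized flow around that solution. They are proved in Sections 3, 4 and 5. The argument differs from [KM] in two main respects.

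1. The wave entering the black hole belongs to the main term, and its flux determines the effective dynamics.
2. At amplitude $\varepsilon$ the transfer takes a time of order $\varepsilon^{-4}$, up to powers of the frequency, while the linearized potential has size $\varepsilon^2$. Gronwall's inequality is replaced by an approximate conservation law for the number of quanta.

The large parameter is an integer $m$. Exponents written as in $m^C$ are absolute constants. Constants implied by $\lesssim$, $\asymp$ and $O$ may depend on the black hole, $s$ and $\delta$, but not on $m$.

### 2.1. Kerr–AdS metric

It suffices to take $a\ge0$. Set $\mu=\cos\theta$, $\Xi=1-a^2$, and
$$\Delta_r=(r^2+a^2)(1+r^2)-2Mr,\qquad \Delta_\theta=1-a^2\mu^2,\qquad \varrho^2=r^2+a^2\mu^2 .$$
The largest root of $\Delta_r$ is $r_+$. In Boyer–Lindquist coordinates, with an azimuth $\phi$ that does not rotate at infinity,
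$$\varrho^2g^{-1}=\Delta_r\partial_r^2+(1-\mu^2)\Delta_\theta\partial_\mu^2-\frac{((r^2+a^2)\partial_t+a(1+r^2)\partial_\phi)^2}{\Delta_r}+\frac{(a(1-\mu^2)\partial_t+\Delta_\theta\partial_\phi)^2}{(1-\mu^2)\Delta_\theta}.$$
Let $y_+=1/r_+$ and $D=y^4\Delta_r=(1+a^2y^2)(1+y^2)-2My^3$. Equation (1.1) becomes
$$P\psi+h|\psi|^2\psi=0,\qquad \psi|_{y=0}=0,\qquad h=1+a^2y^2\mu^2, \tag{2.1}$$
where, with $V=2My-2a^2y^2-2a^2\mu^2$,
$$P=-\partial_yD\partial_y-\partial_\mu(1-\mu^2)\Delta_\theta\partial_\mu+\frac{((1+a^2y^2)\partial_t+a(1+y^2)\partial_\phi)^2}{D}-\frac{(a(1-\mu^2)\partial_t+\Delta_\theta\partial_\phi)^2}{(1-\mu^2)\Delta_\theta}+V.$$
Integrals are taken with respect to $dy\,d\mu\,d\phi/2\pi$.

The regular coordinates are $t^\star=t+F_t(y)$ and $\phi^\star=\phi+F_\phi(y)$. Here $F_t'=-(1+a^2y^2)/D$ and $F_\phi'=-a(1+y^2)/D$, modulo functions smooth up to $y_+$. Choose $F_t,F_\phi$ to vanish for $y\le y_0$, with $F_t\le0$ and with spacelike level sets of $t^\star$.

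Then $P$ is a smooth wave operator on $\mathbb R\times X$, with a timelike boundary at $y=0$ and an outflow boundary at $y=y_+$. The nonlinearity is defocusing and energy subcritical. Smooth compatible data therefore give global smooth solutions, also in the presence of smooth forcing.

### 2.2. Energy space

The horizon is generated by $K=\partial_t+\Omega\partial_\phi$, where $\Omega=a(1+r_+^2)/(r_+^2+a^2)$. The condition $a<r_+^2$ is equivalent to $\Omega<1$, and it makes $K$ timelike in the exterior [HR]. Write
$$P=AK^2+2BK\partial_\phi+H,\qquad H=-\partial_yD\partial_y-\partial_\mu(1-\mu^2)\Delta_\theta\partial_\mu-W\partial_\phi^2+V .$$
Then $A\asymp1/D$ and $B$ is bounded. Moreover $(1-\mu^2)W\asymp1$, because $K$ is timelike and $\Omega<1$.

**Lemma 2.1.** *If $\psi$ is smooth and vanishes at $y=0$, then*
$$\langle H\psi,\psi\rangle\asymp\int D|\partial_y\psi|^2+|\nabla_{\mathbb S^2}\psi|^2+|\psi|^2,\qquad \int D|\psi|^6\lesssim\langle H\psi,\psi\rangle^3 .$$

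*Proof.* The operator $-\partial_\mu(1-\mu^2)\Delta_\theta\partial_\mu-2a^2\mu^2$ maps the positive function $\Delta_\theta^{-1/2}$ to $-a^2(1-\mu^2)\Delta_\theta^{-3/2}$. It is therefore bounded below by $-a^2$.

Since $2M=r_+^3+(1+a^2)r_++a^2/r_+$ and $a<r_+^2$, one has $2My-2a^2y^2\ge2a^2r_+y$. This is at least $a^2$ for $y\ge y_+/2$. Also
$$D=(1-r_+y)\big(1+r_+y+(r_+^2+1+a^2)y^2-a^2y^3/r_+\big)\ge1-r_+^2y^2 .$$
On $y\le y_+/2$, Poincaré's inequality now gives $a^2\int|\psi|^2\le\frac16\int D|\partial_y\psi|^2$. Hence $\langle H\psi,\psi\rangle\ge\frac56\int D|\partial_y\psi|^2$. The right side controls $\int|\psi|^2$, since $\int_0^yD^{-1}$ is integrable in $y$. The first claim follows.

For the second, $D(y)\lesssim D(y')$ when $y'\le y$. Therefore $\sup_yD\|\psi\|^4_{L^4(\mathbb S^2)}\lesssim\int D|\psi|^3|\partial_y\psi|$. Combine this with $\|\psi\|_{L^6(\mathbb S^2)}^6\lesssim\|\psi\|^4_{L^4(\mathbb S^2)}\|\psi\|^2_{H^1(\mathbb S^2)}$ and the Cauchy–Schwarz inequality. ∎

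Let $E$ be the completion of the smooth pairs $u=(u_0,u_1)$, supported in $y<y_+$ and with $u_0|_{y=0}=0$, in the norm
$$\|u\|_E^2=\langle Hu_0,u_0\rangle+\langle Au_1,u_1\rangle .$$
Put $\Pi u=u_0$, $\iota F=(0,F/A)$, and
$$\hat k=-i\partial_\phi,\qquad \hat\lambda u=i\big(u_1,-A^{-1}(Hu_0+2B\partial_\phi u_1)\big),\qquad \hat\omega=\hat\lambda+\Omega\hat k .$$
On each eigenspace of $\hat k$, the operator $\hat\lambda$ is a bounded symmetric perturbation of a standard wave generator. These three operators are thus self-adjoint and commute. For $u=(\psi,K\psi)$ on the level sets of $t$, the equation $P\psi=F$ reads $\partial_tu=-i\hat\omega u+\iota F$.

From now on, fields are even in $\mu$ and contain only the azimuthal numbers
$$k_j=jm-1,\qquad j\in\mathbb Z .$$
This class is preserved by (2.1). The eigenspace $\hat k=k_j$ is called *sector $j$*.

### 2.3. Trapped modes and the cascade

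Let $P(\omega,k)=e^{i\omega t-ik\phi}Pe^{-i\omega t+ik\phi}$. For real $\omega$ it is real and symmetric, and $P(-\omega,-k)=P(\omega,k)$. Let $P_0(\omega,k)$ be its Dirichlet realization on even functions in $\{0<y<y_0\}$. Put $b=(1-\Omega)/10$.

**Proposition 2.2.** *For large $k$ there is a frequency*
$$\omega(k)=k+2-c_*k^{-1/2}+O(k^{-1}),\qquad c_*=\frac{4M}{(1+a)^2\sqrt{\pi\Xi}},$$
*with the following properties.*

1. *For all other $\omega\in[-1,k+4-b/2]$, one has $\|P_0(\omega,k)^{-1}\|\lesssim1+|\omega-\omega(k)|^{-1}$.*
2. *The kernel of $P_0(\omega(k),k)$ is spanned by a positive normalized function $e$, and the inverse on $e^\perp$ is $O(1)$. Moreover $-\langle\partial_\omega P\,e,e\rangle=(2+o(1))\Xi k$.*
3. *One has $\|e\,e^{ik\phi}\|_{H^s}\le C_sk^s$, and $e=O(k^{-\infty})$ with all derivatives away from $y=\mu=0$. In the variables $(Y,Z)=(\Xi k)^{1/2}(y,\mu)$, the function $(\Xi k)^{-1/2}e$ converges to a multiple of $Ye^{-(Y^2+Z^2)/2}$ in the form norm of the harmonic oscillator.*

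For $j\ge1$ write $\omega_j=\omega(k_j)$ and $\kappa_j=-\langle\partial_\omega P\,e,e\rangle$. Let $e_j$ be the function $e$, cut off smoothly to $y\le y_0/2$. The modes taking part in the cascade are selected as follows.

**Lemma 2.3.** *For each $L\ge1$ there are integers $0<p<q$ such that the set $\mathcal B=\{q,j_0,\dots,j_L\}$, where $j_n=p+nq$, has two properties.*

1. *The only relations $i+j=l$ within $\mathcal B$ are $q+j_n=j_{n+1}$.*
2. *Suppose $(\nu_i)_{i\ge1}$ are integers with $\sum_{i\notin\mathcal B}|\nu_i|\le2$ and $\sum\nu_i=\sum i\nu_i=\sum i^{-1/2}\nu_i=0$. Then $\nu=0$.*

*Proof.* Take distinct primes $\ell_0,\dots,\ell_L>L$ and a prime $q>\prod\ell_n^2$. By the Chinese remainder theorem there is $0<p<q$ with $j_n\equiv\ell_n\pmod{\ell_n^2}$ for all $n$. Reduction modulo $q$ proves (1).

The prime $\ell_n$ divides $j_n$ exactly once and divides no other element of $\mathcal B$. Hence the elements of $\mathcal B$ have distinct square-free parts. Square roots of distinct square-free integers are linearly independent over $\mathbb Q$ [Be]. So $\sum i^{-1/2}\nu_i$ vanishes separately on each class of integers with a given square-free part.

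A class on which $\nu\neq0$ contains at least two points of the support, and at most one of them lies in $\mathcal B$. There are consequently at most two such classes. If there is one, the support has at most three points, and strict convexity of $i^{-1/2}$ forces $\nu=0$. If there are two, then
$$\nu=\pm(\mathbf 1_{i_1}-c_1\mathbf 1_{l_1})\pm(\mathbf 1_{i_2}-c_2\mathbf 1_{l_2}),$$
where $l_1\ne l_2$ lie in $\mathcal B$ and $c_n=(l_n/i_n)^{1/2}$ is an integer at least $2$. The condition $\sum\nu_i=0$ gives opposite signs and $c_1=c_2=c$. Then $\sum i\nu_i=0$ gives $(c^{-2}-c)(l_1-l_2)=0$, which is impossible. ∎

Let $j_*=8\max\mathcal B$ and $z\in\mathbb C^{j_*}$. The variables $z_i,\bar z_i$ with $i\notin\mathcal B$ are called *auxiliary*. They vanish on the solution to be constructed, and serve only in the stability estimate.

A monomial $z^\alpha\bar z^\beta$ is *admissible* if $|\alpha|=|\beta|+1\le21$ and its degree in the auxiliary variables is at most one. Its *sector* is $\sum_i i(\alpha_i-\beta_i)$. A function on $X$ is *tempered* if its $H^l$ norm is $O(m^{C+l})$ for every $l$.

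**Proposition 2.4.** *For large $m$ there are a sum $\Psi(z)=\sum z^\alpha\bar z^\beta\Psi_{\alpha\beta}$ over admissible monomials, and polynomials $G_1,\dots,G_{j_*}$ in $(|z_i|^2)_{i\in\mathcal B}$, with the following properties.*

1. *The linear part of $\Psi$ is $\sum z_je_je^{ik_j\phi}$. Each $\Psi_{\alpha\beta}$ is tempered, vanishes at $y=0$, and lies in the sector of its monomial. It is supported in $y\le y_0/2$ unless that sector is $0$.*
2. *If*
$$\dot z_j=(-i\omega_j+G_j)z_j, \tag{2.2}$$
*then $\Psi(z(t^\star))$ satisfies (2.1) with error $\mathcal R(z(t^\star))$. Here $\mathcal R$ is a polynomial with tempered coefficients. Each of its terms has degree at least $43$, or has auxiliary degree at least two, or has a coefficient which is $O(m^{-\infty})$ in $C^\infty(X)$.*
3. *The $G_j$ have no constant term, and their coefficients are $O(m^C)$. In $\operatorname{Re}G_j$ the linear part vanishes and the quadratic part has coefficients $O(m^{-1})$. Modulo terms of degree at least eight in $z$,*
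$$\kappa_q\frac{d|z_q|^2}{dt}=-\sum_{n=0}^{L-1}\rho_n,\qquad \kappa_{j_n}\frac{d|z_{j_n}|^2}{dt}=\rho_{n-1}-\rho_n .$$
*Here $\rho_{-1}=\rho_L=0$, and $\rho_n=8\Gamma_n|z_qz_{j_n}z_{j_{n+1}}|^2$ with $\Gamma_n\asymp1$ for $0\le n<L$.*

Pass to a subsequence of $m$ along which $4\Gamma_n/(\Xi qj_nj_{n+1})\to\gamma_n>0$. Take
$$\varepsilon=\varepsilon_0m^{-\max(s,s_0)},$$
with $\varepsilon_0>0$ fixed later. The constant $s_0$ is chosen so that $\varepsilon m^C\to0$ for each of the finitely many exponents $C$ occurring below.

Set $\tau=\varepsilon^4t/m$, $I=q|z_q|^2/\varepsilon^2$ and $x_n=j_n|z_{j_n}|^2/\varepsilon^2$. Up to errors tending to zero as $m\to\infty$, (2.2) gives
$$\frac{dx_n}{d\tau}=Ix_n(\gamma_{n-1}x_{n-1}-\gamma_nx_{n+1}),\qquad \frac{dI}{d\tau}=-I\sum_n\gamma_nx_nx_{n+1}, \tag{2.3}$$
where $\gamma_{-1}=\gamma_L=0$.

**Lemma 2.5.** *For every $\delta'>0$, (2.3) has a positive solution with $I(0)=L+1$, $\sum x_n=1$, $x_0(0)>1-\delta'$, and $x_L(\tau_*)>1-\delta'$ for some $\tau_*>0$.*

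*Proof.* Both $\sum x_n$ and $I+\sum nx_n$ are conserved. Thus $1\le I\le2L+1$, and a change of time removes $I$ from the equations for $x$.

For the resulting system, argue by induction on $L$; the case $L=0$ is trivial. Take a solution for $L-1$ with tolerance $\delta'/4$, and move a very small part of $x_0(0)$ to $x_L(0)$. By continuous dependence, $x_{L-1}>1-\delta'/2$ at some time. Since $x_{L-1}+x_L$ is nondecreasing, from that time on
$$x_L'\ge\gamma_{L-1}(1-\delta'/2-x_L)x_L .$$
Hence $x_L$ eventually exceeds $1-\delta'$. ∎

Apply the lemma with $\delta'=(L+1)^{1-2s}<1/2$. Let $z(t)$ solve (2.2) with the corresponding initial moduli and with zero auxiliary variables. Put $T=\tau_*m\varepsilon^{-4}$.

For large $m$, the solution exists on $[-3m,T+3m]$, and its rescaled actions converge uniformly to the solution of (2.3). In particular $|z_j|\asymp\varepsilon$ for $j\in\mathcal B$. Write $\Psi=\Psi(z(t^\star))$, and define the real-linear potential
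$$\mathcal Vv=\vartheta_0(t^\star)\,h\,(2|\Psi|^2v+\Psi^2\bar v),$$
where the cutoff $\vartheta_0$ vanishes for $t^\star\le-4$ and equals $1$ for $t^\star\ge-3$.

**Proposition 2.6.** *For large $m$, the propagator of $(P+\mathcal V)v=0$ satisfies $\|U(t,t')\|_{E\to E}\le\varepsilon^{-11}$ for all $t,t'\in[-1,T]$.*

*Proof of Theorem 1.* Let $\vartheta_1$ vanish for $t^\star\le-1$ and equal $1$ for $t^\star\ge-1/2$. Solve
$$P\psi+h|\psi|^2\psi=(1-\vartheta_1(t^\star))\mathcal R,\qquad \psi=\Psi\ \text{ for }t^\star\le-1 .$$
For $t^\star\ge0$ this is a global smooth solution of (2.1). The difference $v=\psi-\Psi$ satisfies
$$(P+\mathcal V)v=-\vartheta_1\mathcal R+O(|\Psi||v|^2+|v|^3).$$
On each level set of $t$, it is supported away from the horizon, and it vanishes at $t=-1$.

Write $\|v\|_E$ for the norm of $(v,Kv)$. Since $\|\iota F\|_E\asymp\|D^{1/2}F\|_{L^2}$, Lemma 2.1 and Proposition 2.6 give, for $t\le T$,
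$$\|v(t)\|_E\lesssim\varepsilon^{-11}\int_{-1}^t\big(\varepsilon^{42}+\|v\|_E^2+\|v\|_E^3\big)\,dt' .$$
As $T+1\le\varepsilon^{-5}$, a continuity argument yields $\|v\|_E\le\varepsilon^{20}$ on $[-1,T]$.

On the bounded interval $-1\le t^\star\le0$, the usual energy and Moser estimates give $\|v[0]\|_s\lesssim\varepsilon^{43}m^{C+s}$. Indeed, first bound $v$ in $H^3\subset L^\infty$; the higher estimates are then linear in the top norm. The nonlinear terms of $\Psi$ have norm $O(\varepsilon^3m^{C+s})$. By Proposition 2.2(3), orthogonality of the sectors, and the choice of $\delta'$,
$$\|\psi[0]\|_s\le C_s\,\varepsilon m^s\,(L+3)^{1/2}q^{s-1/2} \tag{2.4}$$
for large $m$.

In $y<y_0$ one has $t^\star=t$. There the component of $\psi(T)$ in sector $j_L$ has $L^2$ norm $|z_{j_L}(T)|+o(\varepsilon)$, which is at least $\frac12\varepsilon j_L^{-1/2}$. Therefore
$$\|\psi(T)\|_{H^s(\{y<y_0\})}\ge c_s\,\varepsilon m^s\,(Lq)^{s-1/2}. \tag{2.5}$$

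The constants $C_s,c_s$ depend only on $s$ and the black hole. The ratio of the right sides of (2.5) and (2.4) is at least a fixed multiple of $L^{s-1}$. Choose $L$ so that this ratio exceeds $2\max(1,\delta^{-2})$. Then choose $\varepsilon_0$ so that $C_s\varepsilon_0(L+3)^{1/2}q^{s-1/2}=\delta/2$. Finally take $m$ large. All three assertions follow. ∎

## 3. Trapped and radiating modes

### 3.1. The well at infinity

*Proof of Proposition 2.2.* One has $P(\omega,k)=-\partial_yD\partial_y-\partial_\mu(1-\mu^2)\Delta_\theta\partial_\mu+\mathcal U$. With $D_0=(1+a^2y^2)(1+y^2)$, a direct calculation gives
$$\begin{aligned}\mathcal U={}&\Xi^2k^2\Big(\frac{\mu^2}{(1-\mu^2)\Delta_\theta}+\frac{y^2}{D_0}\Big)+\Xi(k^2-\omega^2)\Big(\frac1{\Delta_\theta}-\frac{y^2}{1+y^2}\Big)\\&-\frac{2My^3}{DD_0}\big((1+a^2y^2)\omega-a(1+y^2)k\big)^2+V .\end{aligned}$$
Fix $y_0$ so small that the following hold for $y\le y_0$ and large $k$, with some $c>0$:

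- $\mathcal U\ge ck^2(y^2+\mu^2)-k/c$ for $-1\le\omega\le k+4$;
- $\mathcal U\ge ck^2$ for $-1\le\omega\le k/2$;
- $\partial_\omega\mathcal U\le-ck$ for $k/2\le\omega\le k+4$.

Away from $y=\mu=0$, the first bound gives $\mathcal U\gtrsim k^2$. Pair the equation with $\chi^2u$ for a cutoff $\chi$, and iterate with nested cutoffs. For every $N$ this gives the barrier estimate
$$\|u\|_{H^1(O)}\lesssim\|P(\omega,k)u\|_{L^2(O')}+k^{-N}\|u\|_{L^2(O')}. \tag{3.1}$$
Here $O\Subset O'$ are relatively open subsets of $\{0\le y\le y_0\}$ whose closures avoid $y=\mu=0$. Dirichlet conditions are assumed on any part of the boundary that $O'$ meets.

Now take $\omega=k+w$ with $w$ bounded. In the variables $(Y,Z)$,
$$(\Xi k)^{-1}P(\omega,k)=-\partial_Y^2-\partial_Z^2+Y^2+Z^2-2w-\frac{2M}{(1+a)^2}(\Xi k)^{-1/2}Y^3+O(k^{-1}),$$
where the last term is understood as acting on cut-off Hermite functions. On $Y>0$, with a Dirichlet condition and even parity in $Z$, the oscillator has a simple ground state $Ye^{-(Y^2+Z^2)/2}$ with eigenvalue $4$. Its next eigenvalue is $8$.

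The first bound on $\mathcal U$ allows the standard harmonic approximation by localization and min–max [Sm]. It shows that the second eigenvalue of $(\Xi k)^{-1}P_0$ is $8-2w+o(1)$, and that the ground state converges as stated. The mean of $Y^3$ in the oscillator ground state is $4/\sqrt\pi$. Temple's inequality therefore gives
$$4-2w-2c_*k^{-1/2}+O(k^{-1})$$
for the first eigenvalue.

The other two bounds on $\mathcal U$ show that $P_0$ is positive for $\omega\le k/2$, and that its eigenvalues decrease at rate at least $ck$ for larger $\omega$. This proves (1) and (2). The remaining claims in (3) follow from (3.1) and elliptic regularity, each derivative costing a factor $k$. ∎

### 3.2. The spectrum seen from the boundary

The operator $\hat\omega$ has further spectrum, due to waves behind the barrier. The next lemma shows that these waves are invisible near $y=0$. Write $\|\cdot\|_{\rm loc}$ for the norm of $L^2(\{y<y_0/2\})$.

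For large $k$, let $\mathbf e_k\in E$ be the normalized state of the cut-off mode $e\,e^{-i\omega(k)t+ik\phi}$. Then $(\hat\omega-\omega(k))\mathbf e_k=O(k^{-\infty})$.

**Lemma 3.1.** *Suppose $\hat ku=ku$, and the $\hat\omega$-spectrum of $u$ lies in $[\Omega k,k+4-b]$. Then for every $N$,*
$$\|\Pi u\|_{\rm loc}\lesssim|\langle u,\mathbf e_k\rangle_E|+k^{-N}\|u\|_E .$$

*Proof.* Define $\hat\omega_0$ like $\hat\omega$, but on $\{y<y_0\}$ with Dirichlet conditions. It is self-adjoint with compact resolvent, and its eigenvalues are the $\omega$ for which $P_0(\omega,k)$ has a kernel. By Proposition 2.2,
$$\|w\|_E\lesssim\|(\hat\omega_0-\omega)w\|_E+|\langle w,\mathbf e_k\rangle_E|,\qquad \omega\in[\Omega k,k+4-b]. \tag{3.2}$$

Divide this interval into $O(k^{2N+1})$ pieces of length at most $2k^{-2N}$. Let one piece be centered at $\omega(k)$ and have exactly that length. Decompose $u=\sum u^n$ accordingly.

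If $\omega$ lies in the $n$th piece, then $\|(\hat\omega-\omega)u^n\|_E\lesssim k^{-2N}\|u^n\|_E$. Hence $P(\omega,k)\Pi u^n$ is $O(k^{1-2N})\|u^n\|_E$ in $L^2(\{y<y_0\})$. By (3.1), the same bound holds for $\Pi u^n$ in $H^1(\{5y_0/8<y<7y_0/8\})$. Cut $u^n$ off across this region and apply (3.2) to get
$$\|\Pi u^n\|_{\rm loc}\lesssim|\langle u^n,\mathbf e_k\rangle_E|+k^{1-2N}\|u^n\|_E .$$
Up to $O(k^{-\infty})$, the spectrum of $\mathbf e_k$ lies in the central piece. Summing by Cauchy–Schwarz proves the lemma with $N-3/2$ in place of $N$, and $N$ is arbitrary. ∎

By complex conjugation, the lemma also applies with $(\omega,k)$ replaced by $(-\omega,-k)$.

### 3.3. The outgoing resolvent

Consider sector $0$, where $k=-1$. Let $\widehat P(\omega)$ be the operator on $X$ obtained from $P$ by replacing $\partial_{t^\star}$ with $-i\omega$. The following facts are known from [G2, Wa], which build on [Va]. For each integer $l\ge0$, in a neighborhood of $\{\operatorname{Im}\omega\ge0\}$,
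$$\widehat P(\omega):\{f\in H^{l+1}(X):f|_{y=0}=0,\ \widehat P(0)f\in H^l(X)\}\to H^l(X)$$
is an analytic family of Fredholm operators of index zero, and its kernel consists of smooth functions. Near $y=0$ this is ordinary elliptic boundary regularity.

By [G3], the kernel is trivial for real $\omega\ne\Omega k=-\Omega$. At $\omega=-\Omega$, an element of the kernel is annihilated by $H$, so it vanishes by Lemma 2.1. Thus $\widehat P(\omega)^{-1}$ is analytic near the real axis.

Returning to the coordinates $(t,\phi)$ gives the outgoing inverse $R(\omega)$ of $P(\omega,-1)$. For $\operatorname{Im}\omega>0$, outgoing solutions have finite energy, so $\Pi(\hat\omega-\omega)^{-1}\iota=iR(\omega)$.

Let $\omega$ be real, let $g$ be supported in $y\le y_0/2$, and put $u=R(\omega)g$. Integration by parts gives, for every $y_1\in(y_0/2,y_+)$,
$$\operatorname{Im}\langle u,g\rangle=\operatorname{Im}\int_{y=y_1}D\bar u\,\partial_yu\,d\mu=(\omega+\Omega)(1+a^2y_+^2)\int_{y=y_+}|u|^2d\mu . \tag{3.3}$$

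**Lemma 3.2.** *The following hold in sector $0$.*

1. *If $\chi\in C_c^\infty(\mathbb R)$, $n\in\{0,1\}$, and $F$ is supported in $y\le y_0/2$, then*
$$\|\Pi e^{-it\hat\omega}(\operatorname{sgn}\hat\lambda)^n\chi(\hat\omega)\iota F\|_{\rm loc}\lesssim\langle t\rangle^{-2}\|F\|_{L^2}.$$
2. *For fixed $i,j\ge1$, let $g_{ij}=he_ie_je_{i+j}$ and $\omega_{ij}=\omega_i+\omega_j-\omega_{i+j}=1+o(1)$. Then*
$$\Gamma_{ij}:=\operatorname{Im}\langle R(\omega_{ij})g_{ij},g_{ij}\rangle\asymp1 .$$

*Proof.* (1) By Stone's formula, the localized spectral density is $(R(\omega)-R(\omega)^*)/2\pi$. It is analytic, and by (3.3) and polarization it vanishes at $\omega=-\Omega$. Its product with $\operatorname{sgn}(\omega+\Omega)^n\chi(\omega)$ is therefore continuous, piecewise smooth and compactly supported. Integrate by parts twice.

(2) Write $g=g_{ij}\ge0$. By Proposition 2.2(3) and scaling, the measures $yg\,dy\,d\mu$ converge to a positive multiple of the point mass at $y=\mu=0$.

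Let $F$ be supported in $3y_0/4<y<y_0$. Then $R^*F$ solves the homogeneous Dirichlet problem near the support of $g$, so $|R^*F|\lesssim y\|F\|_{L^2}$ there. By duality, $Rg$ is bounded in $L^2(\{3y_0/4<y<y_0\})$. Interior regularity and the middle expression in (3.3) give the upper bound.

For the lower bound, $P(\omega,-1)$ is the sum of a radial operator and a self-adjoint angular operator. The last expression in (3.3) is at least the contribution of the angular ground state $S(\mu)$, which is even and positive.

Let $u_D$ and $u_{\rm out}$ be the corresponding radial solutions, normalized by $u_D(0)=0$, $u_D'(0)=1$ and $|u_{\rm out}|\to1$ at the horizon. Their Wronskian $\mathcal W$ is continuous in $\omega$, and is nonzero since there is no real pole. Beyond the support of $g$, the $S$-component of $Rg$ is
$$\mathcal W^{-1}u_{\rm out}\int u_DS\,g\,dy\,d\mu .$$
The integral tends to a positive limit, and $\omega_{ij}+\Omega\to1+\Omega>0$. ∎

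## 4. Construction of the approximate solution

*Proof of Proposition 2.4.* Insert $\Psi(z(t^\star))$ into (2.1), with $\partial_{t^\star}$ acting through (2.2). Discard terms of auxiliary degree at least two, and solve by induction on the degree.

An admissible monomial in sector $j$ has frequency
$$\omega_{\alpha\beta}=\sum_i(\alpha_i-\beta_i)\omega_i=k_j+2-c_*m^{-1/2}\sum_i(\alpha_i-\beta_i)i^{-1/2}+O(m^{-1}).$$
Call it *resonant* if $\alpha-\beta=\mathbf 1_j$. In that case it is $z_j$ times a product of factors $|z_i|^2$ with $i\in\mathcal B$.

The equation for the coefficient of a nonresonant monomial is
$$P(\omega_{\alpha\beta},k_j)\Psi_{\alpha\beta}=F_{\alpha\beta},$$
interpreted in the regular coordinates. The source $F_{\alpha\beta}$ is determined by earlier steps. For a resonant monomial the left side has the additional term $iG_{\alpha\beta}\,\partial_\omega P\,e_j$, where $G_{\alpha\beta}$ is the new coefficient of $G_j$.

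The induction also maintains that coefficients in sectors $j\ne0$ are $O(m^{-\infty})$ away from $y=0$. A cubic term in such a sector has at least one factor in a nonzero sector. So the source has the same property, and it is supported in $y\le y_0/2$. There are four cases.

- If $j=0$, then $\omega_{\alpha\beta}=1+o(1)$. Use $\widehat P(\omega_{\alpha\beta})^{-1}$, which is uniformly bounded from $H^l$ to $H^{l+1}$.
- If $j\le-1$, then $-\omega_{\alpha\beta}=|k_j|-2+o(1)$. Use Proposition 2.2(1) for $P_0(-\omega_{\alpha\beta},-k_j)$.
- If $j\ge1$ and the monomial is nonresonant, apply Lemma 2.3(2) to $\alpha-\beta-\mathbf 1_j$. It gives $|\omega_{\alpha\beta}-\omega_j|\gtrsim m^{-1/2}$, so Proposition 2.2(1) applies.
- If the monomial is resonant, choose $G_{\alpha\beta}$ to make the total source orthogonal to the kernel. This is possible since $\kappa_j\asymp m$. Then invert on the orthogonal complement.

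In the last three cases, (3.1) and elliptic regularity show that the solution is tempered and is $O(m^{-\infty})$ away from $y=0$. Cut it off to $y\le y_0/2$, at the cost of an error $O(m^{-\infty})$.

There are twenty steps. Each loses a power of $m$ that depends only on the degree, so all exponents are absolute. This proves (1), (2) and the coefficient bounds.

It remains to find $\operatorname{Re}G_j$. In degree three, the operators and sources in sectors $j\ne0$ are real. Hence the coefficients of $\Psi$ in these sectors are real, apart from the factor $e^{ik_j\phi}$, and the linear part of $G_j$ is imaginary.

The cubic monomials in sector $0$ are $z_iz_j\bar z_{i+j}$. In $y<y_0$, the corresponding terms of $\Psi$ are
$$f_{ij}=-c_{ij}\,z_iz_j\bar z_{i+j}\,R(\omega_{ij})g_{ij},$$
where $c_{ij}=2$ if $i\ne j$ and $c_{ii}=1$.

Let $\mathcal N_l$ be the resonant quintic part of $h|\Psi|^2\Psi$ in sector $l$. In degree five, all other terms in the solvability condition are real multiples of resonant monomials. Therefore, to leading order,
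$$\kappa_l\frac{d|z_l|^2}{dt}=2\operatorname{Im}\big(\bar z_l\langle\mathcal N_l,e_l\rangle\big),$$
and only terms containing some $f_{ij}$ contribute.

The function $f_{ij}$ enters $\mathcal N_{i+j}$ through $c_{ij}hz_iz_je_ie_j\bar f_{ij}$. It enters $\mathcal N_i$ through $2hz_{i+j}\bar z_je_{i+j}e_jf_{ij}$, and similarly for $\mathcal N_j$. No other product containing it is resonant. Thus the rate
$$2c_{ij}^2\,\Gamma_{ij}\,|z_iz_jz_{i+j}|^2$$
is added to $\kappa_{i+j}\,d|z_{i+j}|^2/dt$. It is subtracted from the corresponding expressions for $i$ and for $j$, twice if $i=j$.

Lemma 3.2(2) and $\kappa_j\asymp m$ give the bound $O(m^{-1})$ on the quadratic coefficients. For the variables in $\mathcal B$, only triples contained in $\mathcal B$ occur. Lemma 2.3(1) then gives the stated equations. ∎

## 5. Polynomial bounds for the linearized equation

### 5.1. The number of quanta

Let $\mathcal K$ be the space with norm $\|u\|^2=\langle|\hat\lambda|^{-1}u,u\rangle_E$. In this section an unmarked norm always refers to $\mathcal K$. Put
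$$\sigma(u,u')=\operatorname{Im}\langle\hat\lambda^{-1}u,u'\rangle_E,\qquad J=i\operatorname{sgn}\hat\lambda,$$
so that $\|u\|^2=\sigma(Ju,u)$.

Since $\hat\lambda^{-1}\iota F=(iH^{-1}F,0)$, Lemma 2.1, interpolation and duality give
$$\sigma(\iota F,u)=\operatorname{Re}\langle F,\Pi u\rangle,\qquad \|\iota F\|\lesssim\|F\|_{L^2},\qquad \|\Pi u\|_{L^2}\lesssim\|u\|. \tag{5.1}$$
A bounded potential $v\mapsto V_1v+V_2\bar v$ with $V_1$ real is therefore a bounded perturbation on $\mathcal K$, and its propagator preserves $\sigma$. Such a propagator has the same norm as its inverse, since $U^{-1}=-JU^{\mathsf T}J$.

Write $\mathcal V=\mathcal V_0+\mathcal V_1$. Here $\mathcal V_0$ consists of the terms of degree two and four in $z$, without the cutoff $\vartheta_0$. Each of these terms contains a factor $e_j$. So $\mathcal V_0$ is supported in $y\le y_0/2$, and it is defined for $-3m\le t\le T+3m$. One has
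$$\|\mathcal V_0\|_{L^\infty}\lesssim\varepsilon^2m^C,\qquad \|\mathcal V_1\|_{L^\infty}\lesssim\varepsilon^6m^C\quad(-1\le t\le T).$$

Introduce the detuning $\hat d=\hat\omega-\hat k-2$. Define $\Theta$ as follows:

- on sector $0$, it is $\chi(\hat d)$, where $\chi\in C_c^\infty(\mathbb R;\mathbb R)$ equals $1$ on $[-2,2]$;
- on sectors $1,\dots,j_*$, it is $\mathbf 1_{|\hat d|\le b}$;
- on all other sectors, it is zero.

For a time interval $\mathcal I$, set
$$[u]_{\mathcal I}=\sup_{t\in\mathcal I}\big(\|\Pi e^{-it\hat\omega}\Theta u\|_{\rm loc}+\|\Pi e^{-it\hat\omega}J\Theta u\|_{\rm loc}\big)\lesssim\|u\|.$$

### 5.2. Slowly switched interactions

Let $\vartheta(t)$ be supported in an interval $\mathcal I\subset[-3m,T+3m]$ of length at most $3m$, and suppose $\partial_t^l\vartheta=O(m^{-l})$. Let $S$ be the scattering operator of $\vartheta\mathcal V_0$. That is, $S$ is the propagator across $\mathcal I$ for the variable $e^{it\hat\omega}u(t)$.

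**Lemma 5.1.** *One has $\big|\|Su\|^2-\|u\|^2\big|\lesssim m^C\big(\varepsilon^2[u]_{\mathcal I}^2+\varepsilon^6\|u\|^2\big)$.*

*Proof.* The Dyson series and (5.1) give $\|S-1\|\lesssim\varepsilon^2m^C$, and also the localized bound
$$|\sigma((S-1)u,u')|\lesssim\varepsilon^2m^C\sup_{\mathcal I}\|\Pi e^{-it\hat\omega}u\|_{\rm loc}\,\sup_{\mathcal I}\|\Pi e^{-it\hat\omega}u'\|_{\rm loc}. \tag{5.2}$$
Write $S=S_1+S_2$, with $S_1$ complex-linear and $S_2$ antilinear. Three restrictions on these operators are needed.

*Detuning.* The group $e^{-i\tau\hat d}$ acts on free solutions by $\psi(t,\phi)\mapsto e^{2i\tau}\psi(t+\tau,\phi+\tau)$. Hence $S^\tau=e^{i\tau\hat d}Se^{-i\tau\hat d}$ is the scattering operator of the correspondingly transformed potential.

By (2.2), the $l$th derivative of $e^{i(k_j+2)t}z_j$ is $O(\varepsilon m^{-l/2})$. So the $l$th $\tau$-derivative of the transformed potential is $O(\varepsilon^2m^{C-l/2})$ in $L^1_tL^\infty$. Differentiating the Dyson series gives $\|\partial_\tau^lS^\tau\|\lesssim m^{-l/2}$, uniformly in $\tau$.

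Choose a real even Schwartz function $\rho$ whose Fourier transform equals $1$ near zero and is supported in $(-b,b)$. Taylor's formula gives
$$S=\int\rho(\tau)S^\tau d\tau+O(m^{-\infty}).$$
Up to this error, $S_1$ connects detunings $d,d'$ only if $|d-d'|<b$, and $S_2$ only if $|d+d'|<b$.

*Sectors.* Terms of order at least three in the Dyson series are $O(\varepsilon^6m^C)$. The antilinear parts of the first two terms connect sectors $j,j'$ only if $|j+j'|\le8\max\mathcal B=j_*$.

*Visibility.* Apply Lemma 3.1, its conjugate version and (5.2). Up to $O(m^{-\infty})$, the operator $S-1$ vanishes on, and has no component in, the part of the joint spectrum outside the following four sets:

- (a) $j=0$, where $\lambda=d+1+\Omega$;
- (b) $j\ge1$, $\lambda>0$, $|d|\le b$;
- (c) $j\ne0$, $\lambda>0$, $d\ge2-b$;
- (d) $j\ne0$, $\lambda<0$, $d\le-2+b$.

On these sets, $\lambda$ has the sign of $d+1+\Omega$. The sets (b), (c) and (d) stay at distance greater than $b$ from $d=-1-\Omega$.

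Now consider the commutator $[J,S]$. It contains only the parts of $S_1$ connecting opposite signs of $\lambda$, and the parts of $S_2$ connecting equal signs.

In the first case, $|d-d'|<b$ forces both states to be of type (a), with detuning within $b$ of $-1-\Omega$. In the second case, $|d+d'|<b$ forces both signs to be positive, and then $d,d'<1+\Omega+b<2-b$. Both states are thus of type (a) or (b), with $|d|,|d'|\le2$. By the restriction on sectors, $j,j'\le j_*$. In each case $\Theta=1$ on both states, so
$$[J,S]=\Theta[J,S]\Theta+O(\varepsilon^6m^C).$$

Since $S$ preserves $\sigma$,
$$\|Su\|^2-\|u\|^2=\sigma([J,S]u,Su)=\sigma([J,S-1]\Theta u,\Theta Su)+O(\varepsilon^6m^C)\|u\|^2 .$$
By (5.2), the first term on the right is $O(\varepsilon^2m^C)[u]_{\mathcal I}[Su]_{\mathcal I}$. Finally, $[Su]_{\mathcal I}\le[u]_{\mathcal I}+O(\varepsilon^2m^C)\|u\|$. ∎

### 5.3. The exceptional components

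Let $u$ be a $\mathcal K$-valued solution of $(P+\mathcal V)v=0$ on $[t_0,t_1]\subset[-1,T]$. Put $\tilde u(t)=e^{it\hat\omega}u(t)$ and $\mathcal M=\sup_{[t_0,t_1]}\|u\|$.

**Lemma 5.2.** *For $t'\in[t_0,t_1]$ and $\mathcal I=[t'-3m,t'+3m]$,*
$$[\tilde u(t')]_{\mathcal I}\lesssim m^C\big(\varepsilon^2\mathcal M+\varepsilon^{-4}\|u(t_1)\|\big).$$

*Proof.* In sector $0$, use Duhamel's formula backward from $t_1$. The free term is $O(\|u(t_1)\|)$. By Lemma 3.2(1), the potential $\mathcal V_0$ contributes $O(\varepsilon^2m^C\mathcal M)$. The potential $\mathcal V_1$ contributes $O(T\varepsilon^6m^C\mathcal M)$, which is of the same form.

In a sector $1\le j\le j_*$, Lemma 3.1 reduces the claim to a bound on $\sigma(\mathbf e_{k_j},u(t'))$ and $\sigma(i\mathbf e_{k_j},u(t'))$. These pairings are estimated by transporting them forward in time.

Let $\zeta$ solve the linearization of (2.2) along $z$, with $\zeta_j(t')\in\{1,i\}$ and all other components zero at $t'$. On $[t'-2,T]$,
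$$|\zeta|\lesssim\varepsilon^{-2}m^C. \tag{5.3}$$
Indeed, the auxiliary components decouple, and their growth rate $\operatorname{Re}G_j$ is $O(\varepsilon^4/m)=O(1/T)$. For the components in $\mathcal B$, use actions and phases. The equations for the actions are closed, with Lipschitz constant $O(1/T)$, so variations of the actions stay $O(\varepsilon)$. The phase velocities depend only on the actions, with Lipschitz constant $O(m^C)$. So variations of the phases are $O(\varepsilon^{-1}+\varepsilon m^CT)$. This proves (5.3).

Let $\vartheta_2$ vanish on $(-\infty,-2]$ and equal $1$ on $[-1,\infty)$. For $t\in[t',t_1]$, define
$$\eta=\vartheta_2(t^\star-t')\,d\Psi(z(t^\star))\,\zeta(t^\star),$$
and identify $\eta$ with the state $(\eta,K\eta)$. Differentiating Proposition 2.4(2) shows that $(P+\mathcal V)\eta$ is $O(\varepsilon^{40}m^C)$, apart from the commutator with $\vartheta_2$.

That commutator is supported where $t^\star\in[t'-2,t'-1]$, and there $|\zeta|\lesssim1$. Since $t\ge t'$, this region lies in $y>y_0$, where only the coefficients in sector $0$ survive. The commutator is therefore $O(\varepsilon^2m^C)$. Moreover $F_t$ diverges logarithmically at the horizon. So at time $t$ the support of the commutator has measure $O(e^{-c(t-t')})$, for some $c>0$. Hence
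$$\int_{t'}^{t_1}\|(P+\mathcal V)\eta\|_{L^2}\,dt\lesssim\varepsilon^2m^C .$$

At time $t'$, the function $\eta$ is supported in a fixed compact subset of $\{y<y_+\}$. Up to an error $O(\varepsilon^2m^C)$ in $\mathcal K$, it equals $\zeta_j(t')\mathbf e_{k_j}$ times a normalizing factor comparable to $m$. Duhamel's formula for $P$, together with (5.3), gives $\|\eta(t_1)\|\lesssim\varepsilon^{-4}m^C$.

By (5.1) and the symmetry of $\mathcal V$,
$$\frac d{dt}\sigma(\eta,u)=\operatorname{Re}\langle(P+\mathcal V)\eta,\Pi u\rangle .$$
Integrating from $t'$ to $t_1$ proves the required bound. ∎

### 5.4. Summation over time intervals

*Proof of Proposition 2.6.* Keep the notation of Section 5.3, and let $\tau_n=t_0+nm$. Fix cutoffs varying on the scale $m$ as follows. The function $\vartheta_n^{\rm in}$ rises from $0$ to $1$ on $[\tau_{n-1},\tau_n]$, and $\vartheta_n^{\rm out}$ falls from $1$ to $0$ on $[\tau_n,\tau_{n+1}]$. Both are constant elsewhere.

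Let $I_n$ and $O_n$ be the propagators of $\vartheta_n^{\rm in}\mathcal V_0$ and $\vartheta_n^{\rm out}\mathcal V_0$ across these two intervals, acting on the variable $e^{it\hat\omega}u$. Each differs from the identity by $O(\varepsilon^2m^C)$.

Put $w_n=O_n\tilde u(\tau_n)$ and $w=I_n^{-1}\tilde u(\tau_n)$. Let $S$ and $S'$ be the scattering operators for the cutoffs $\vartheta_n^{\rm in}\vartheta_n^{\rm out}$ and $\vartheta_n^{\rm in}\vartheta_{n+1}^{\rm out}$. Then
$$w_n=Sw,\qquad w_{n+1}=S'w+O(\varepsilon^6m^C\mathcal M),$$
where the error comes from $\mathcal V_1$. Since $w=\tilde u(\tau_n)+O(\varepsilon^2m^C\mathcal M)$, Lemmas 5.1 and 5.2 give
$$\big|\|w_{n+1}\|^2-\|w_n\|^2\big|\lesssim m^C\big(\varepsilon^6\mathcal M^2+\varepsilon^{-6}\|u(t_1)\|^2\big).$$

There are $O(\varepsilon^{-4})$ intervals. On each of them, $\|u(t)\|$ is comparable to $\|w_n\|$. Summing backward from $t_1$ yields
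$$\mathcal M^2\lesssim m^C\big(\varepsilon^2\mathcal M^2+\varepsilon^{-10}\|u(t_1)\|^2\big).$$
The first term on the right is absorbed, so $\|U(t_0,t_1)\|_{\mathcal K\to\mathcal K}\le\varepsilon^{-6}$ for large $m$. The inverse $U(t_1,t_0)$ has the same norm.

Finally, let $u\in E$. Then
$$U(t,t')u=e^{-i(t-t')\hat\omega}u-\int_{t'}^tU(t,t'')\,\iota\mathcal V\,\Pi e^{-i(t''-t')\hat\omega}u\,dt'' .$$
By (5.1) and the bound on $\mathcal K$, this gives $\|\Pi U(t,t')u\|_{L^2}\lesssim\varepsilon^{-8}m^C\|u\|_E$. Duhamel's formula for the free group on $E$ then gives
$$\|U(t,t')u\|_E\lesssim\varepsilon^{-10}m^C\|u\|_E .$$
For large $m$ this implies the stated bound. ∎
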